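\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newcommand{\abs}[1]{\vert#1\vert}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\pair}[2]{\langle#1,#2\rangle}
\newcommand{\ptp}{\mathbin{\widehat{\otimes}}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\Av}{\mathbb E}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dg}{dg}
\DeclareMathOperator{\db}{db}
\DeclareMathOperator{\wdg}{w.dg}
\DeclareMathOperator{\wdb}{w.db}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\sgn}{sgn}
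\DeclareMathOperator{\dist}{dist}

\title{Computing the homological dimensions of uniform algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Global dimension, Hochschild cohomology, uniform algebra, disc algebra, $C^*$-algebra}
\subjclass[2020]{Primary 46M18; Secondary 46H25, 46J10, 46L05}

\begin{document}

\begin{abstract}
We prove that $C[0,1]$ and the disc algebra have infinite global homological dimension. More generally, we compute the global dimension and the bidimension of every separable uniform algebra: the two are equal, and their value is $0$, $2$ or~$\infty$. A uniform algebra other than $C(K)$ has non-zero cohomology with dual coefficients in every degree, which extends a theorem of Sheinberg from degree one. The argument for $C[0,1]$ applies to every unital $C^*$-algebra that has a self-adjoint element with uncountable spectrum.
\end{abstract}

\maketitle

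\section{Introduction}

Amenability is a statement about cohomology in degree one, and for most classical Banach algebras it was decided long ago. Far less is known about the degree beyond which all cohomology vanishes. Helemskii's global dimension theorem says that a commutative Banach algebra with infinitely many characters has global dimension at least~$2$. The value $2$ is attained by $C(K)$ when $K$ is an infinite compact metric space with an empty derived set of finite order (see \cite{Hel89,Tab}). The value $\infty$ is attained by $L^1(G)$ for non-compact amenable $G$ \cite{She73}, and by $C(K)$ for certain non-metrisable $K$ \cite{Mor}.

These results leave out the most familiar uniform algebras. Finding the global dimension of $C[0,1]$, or just deciding whether it exceeds~$2$, is an old problem of Helemskii; see \cite{Hel89,Hel94}. To our knowledge the value for the disc algebra has not been found either. Here we show that both are infinite, and we determine the value for all separable uniform algebras.

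The proof gives two further results, neither of which needs separability. Sheinberg \cite{She77} showed that an amenable uniform algebra must be $C(K)$. We reach the same conclusion if cohomology with dual coefficients vanishes in \emph{any one} degree $n\geq1$, that is, if the algebra is $n$-amenable in the sense of \cite{Pat}. We also show that the global dimension is infinite for a large class of $C^*$-algebras, including the CAR algebra and all infinite-dimensional von Neumann algebras.

Our argument has parallels with the work of Choi and Heath \cite{CH} on derivations from the disc algebra to its dual. Following Morris, they test a derivation $D$ on expressions $e^{-a}D(e^a)$, and are led to an annihilating measure which determines~$D$. They then control $D$ by factoring it through an explicit $L^2$-space. We use none of their theorems, but similar objects appear here in higher degrees. Our cocycles factor through explicit $L^2$-spaces, which for proper uniform algebras come from annihilating measures. We test them on chains of successive quotients, the higher analogues of $e^{-a}\otimes e^a$. Square-summability is then what prevents the cocycles from having a common bounded primitive.

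\subsection*{Notation and conventions}
Algebras and modules are complete and unital, and module actions are contractive. A \emph{morphism} is a bounded module map. Our reference for Banach homology is \cite{Hel89}.
\begin{itemize}
\item $\cH^n(A,M)$ is the continuous Hochschild cohomology of $A$ with coefficients in a bimodule~$M$. For left modules $X$ and $Y$ we have $\Ext^n_A(X,Y)=\cH^n(A,\cL(X,Y))$, where $\cL$ denotes the bounded linear maps.
\item The \emph{global dimension} $\dg A$ is the supremum of those $n$ for which some $\Ext_A^n(X,Y)$ is non-zero. The \emph{bidimension} $\db A$ is defined in the same way from $\cH^n(A,M)$. Allowing only dual modules $Y$ and dual bimodules $M$ gives the \emph{weak} dimensions $\wdg A$ and $\wdb A$. Thus
\[ \wdg A\leq\dg A\leq\db A,\qquad \wdg A\leq\wdb A\leq\db A. \]
\item $K$ is a non-empty compact Hausdorff space. We put $K^{(0)}=K$, and $K^{(j+1)}$ is the set of non-isolated points of~$K^{(j)}$. We say that $K$ has \emph{finite height} if $K^{(j)}=\emptyset$ for some integer $j$, and \emph{infinite height} otherwise.
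\item A uniform algebra on $K$ is \emph{proper} if it is not $C(K)$. A \emph{Hilbert module} is a left module whose underlying space is a Hilbert space.
\end{itemize}

\section{The classification}

Here is the complete list of values.

\begin{thm}\label{t:main}
Let $A$ be a separable uniform algebra on $K$. Then
\[ \dg A=\db A=\begin{cases}
0&\text{if $K$ is finite,}\\
2&\text{if $A=C(K)$, with $K$ infinite and of finite height,}\\
\infty&\text{in all other cases.}
\end{cases} \]
\end{thm}

The first two cases are known. The third follows from the next two theorems, which are proved in Sections \ref{s:proper} and~\ref{s:cstar}.

\begin{thm}\label{t:proper}
Let $A$ be a proper uniform algebra. There is a Hilbert module $X$ such that, for each $n\geq1$, we have $\Ext^n_A(X,Y^{**})\neq0$ for some left module~$Y$. Hence $\wdg A=\infty$.
\end{thm}

\begin{thm}\label{t:cstar}
Let $A$ be a $C^*$-algebra with a unital $C^*$-subalgebra $C(K)$, where $K$ has infinite height. There is a left module $X$ such that, for each $n\geq1$, we have $\Ext^n_A(X,Y)\neq0$ for some left module~$Y$. Hence $\dg A=\infty$.
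\end{thm}

\subsection{The finite values}
We include the short argument for the known cases.

\begin{proof}[Proof of Theorem~\ref{t:main}, given Theorems \ref{t:proper} and~\ref{t:cstar}]
We need only consider $A=C(K)$ with $K$ of finite height. Since $A$ is separable, $K$ is metrisable. If $K$ is finite then $A$ is a projective bimodule, so $\db A=0$. If $K$ is infinite, the global dimension theorem gives $\dg A\geq2$, and it remains to prove that $\db A\leq 2$.

Let $I_j$ be the ideal of functions vanishing on $K^{(j)}$, so that
\[ 0=I_0\subseteq I_1\subseteq\dots\subseteq I_m=A \]
for some~$m$. When $K$ is metrisable, every closed ideal of $C(K)$ is a projective module \cite[Ch.~IV]{Hel89}, and is complemented as a Banach space by the Borsuk--Dugundji theorem \cite{Dug}. So $Q=I_{j+1}/I_j$ has an admissible projective resolution of length one, both as a left and as a right module. The tensor product of these resolutions is an admissible projective resolution of the bimodule $Q\ptp Q$, of length two.

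Now $Q=c_0(K^{(j)}\setminus K^{(j+1)})$. If $(e_p)$ is its standard basis, the map $f\mapsto\sum_p f(p)\,e_p\otimes e_p$ is contractive from $Q$ to $Q\ptp Q$, by averaging over signs. It is a bimodule map and a right inverse to multiplication. Hence the bimodule $Q$ has projective dimension at most~$2$. By the long exact sequence of $\Ext$, so do $I_1,\dots,I_m=A$.
\end{proof}

\subsection{Everything except the end faces}\label{ss:machine}
This subsection contains the part of the proof that Theorems \ref{t:proper} and~\ref{t:cstar} share. Fix a Banach algebra $A$, a left module $X$ and an integer $n\geq1$.

Let $B_k=A^{\ptp(k+1)}\ptp X$, with $A$ acting on the leftmost factor. We write elementary tensors as $a_k\otimes\dots\otimes a_0\otimes\xi$. For $0\leq i\leq k$, the \emph{face map} $d_i:B_k\to B_{k-1}$ replaces the tensor sign to the right of $a_i$ by multiplication. Put $\partial=\sum_i(-1)^id_i$. Up to signs this is the bar resolution of $X$, so $\Ext^*_A(X,Y)$ is the cohomology of the complex of morphisms $B_k\to Y$, $k\geq0$.

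From now on we take
\[ Y=B_n/\,\overline{\partial B_{n+1}}\,. \]
The quotient map $q:B_n\to Y\subseteq Y^{**}$ is an $n$-cocycle. By a \emph{primitive} we mean a morphism
\[ G:B_{n-1}\to Y^{**}\qquad\text{with}\qquad G\partial=q. \]
If $\Ext_A^n(X,Y^{**})=0$ then a primitive exists. If $\Ext_A^n(X,Y)=0$ then there is one with values in~$Y$.

To test $G$ we need functionals on~$Y$. Let $H$ be a Hilbert module and let $\rho:X\to H$ be a contractive morphism. For $T_0,\dots,T_k\in\cL(H)$, define a morphism $\Alt(T_0,\dots,T_k):B_k\to H$ by
\begin{equation}\label{eq:alt}
a_k\otimes\dots\otimes a_0\otimes\xi\longmapsto
\sum_\gamma\sgn(\gamma)\,a_kT_{\gamma(k)}\cdots a_1T_{\gamma(1)}\,a_0T_{\gamma(0)}\,\rho(\xi),
\end{equation}
where $\gamma$ runs over the permutations of $\{0,\dots,k\}$. Put
\[ W(T_1,\dots,T_n)=\Alt(I,T_1,\dots,T_n). \]
This is multilinear and alternating in the $T_j$, and it vanishes if some $T_j$ is~$I$. Its norm is at most $(n+1)!$ when the $T_j$ are contractions.

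\begin{lem}\label{l:W}
Let $T_1,\dots,T_n$ be contractions on $H$.
\begin{enumerate}
\item $W(T_1,\dots,T_n)\circ\partial=0$.
\item If $0<i<n$ and $S_1,\dots,S_m$ are contractions on $H$, then
\[ \Bigl\Vert\sum_{1\leq k<l\leq m}\frac{W(T_1,\dots,T_{i-1},S_k,S_l,T_{i+2},\dots,T_n)}{l-k}\Bigr\Vert\leq 2m\,(n+1)!\,. \]
\end{enumerate}
\end{lem}

\begin{proof}
Composing with $d_i$ inserts the identity operator to the right of~$a_i$. So, sorting permutations by the position of the first argument, we have
\[ \Alt(T_0,\dots,T_n)\circ\partial=\Alt(I,T_0,\dots,T_n). \]
When $T_0=I$ the right-hand side has two equal arguments, which proves~(i).

By antisymmetry, the sum in (ii) is half the corresponding sum over all $k\neq l$. Apply the latter to an elementary tensor whose factors have norm at most~$1$, and take the inner product with a unit vector. Each permutation in \eqref{eq:alt} contributes an expression
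\[ \pm\sum_{k\neq l}\frac{\pair{RS_l\zeta}{S_k^*\eta}}{l-k}\,, \]
where the operator $R$ and the vectors $\zeta,\eta$ have norm at most $1$ and do not depend on $k$ or~$l$. By Hilbert's inequality, the matrix with off-diagonal entries $(l-k)^{-1}$ and zero diagonal has norm at most~$\pi$. Each contribution therefore has modulus at most $\pi m$, and (ii) follows.
\end{proof}

By (i), $W(T_1,\dots,T_n)$ induces a morphism $Y\to H$ of the same norm. We use the same symbol for it.

A \emph{configuration} is a list of positive integers
\[ x_0<t_1<x_1<t_2<\dots<t_n<x_n<N. \]
Fix a free ultrafilter on the positive integers. For a bounded function $\Phi$ of the configuration, put
\[ \Lim\Phi=\lim_{x_0}\lim_{t_1}\lim_{x_1}\cdots\lim_{t_n}\lim_{x_n}\lim_N\Phi, \]
with all limits taken along the ultrafilter. Thus the limit in $N$ is taken first. A \emph{test system} consists of the following data:
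\begin{itemize}
\item for each $N$, a Hilbert module $H$, a functional $\Lambda\in H^*$ with $\norm\Lambda\leq2$, and contractions $P_1,\dots,P_N$ on $H$;
\item a contractive morphism $\rho:X\to H$, depending only on $N$ and $x_0$;
\item an element $u$ of the unit ball of $B_n$, depending only on $N$ and $x_0,\dots,x_n$, such that $d_iu$ does not depend on $x_i$ when $0<i<n$.
\end{itemize}
Given a test system and a primitive $G$, we write, for each configuration,
\[ W=W(P_{t_1},\dots,P_{t_n}),\qquad \omega=\Lambda\circ W,\qquad \Phi_i=\pair{Gd_iu}{\omega}\quad(0\leq i\leq n). \]
Each $\Phi_i$ is bounded in modulus by the constant $C=2(n+1)!\,\norm G$.

\begin{prop}\label{p:ends}
For every test system and every primitive,
\[ \Lim\omega(u)=\Lim\Phi_0+(-1)^n\Lim\Phi_n\,. \]
\end{prop}

\begin{proof}
Since $G\partial=q$, we have $\omega(u)=\sum_{i=0}^n(-1)^i\Phi_i$. So it is enough to show that $\Lim\Phi_i=0$ when $0<i<n$.

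Fix such an $i$, and fix the variables that precede~$t_i$. Taking the limits of $\Phi_i$ in the variables that follow $t_{i+1}$ leaves a function $\phi(t_i,t_{i+1})$, because $\Phi_i$ does not depend on~$x_i$. We show that $L=\lim_t\lim_{t'}\phi(t,t')$ is zero.

Let $x_{i-1}<r_1<\dots<r_m$, with gaps of at least~$2$. The element $Gd_iu$ does not depend on $t_i$ or $t_{i+1}$. So Lemma~\ref{l:W}(ii), applied with $S_k=P_{r_k}$ before the limits are taken, gives
\[ \Bigl\vert\sum_{k<l}\frac{\phi(r_k,r_l)}{l-k}\Bigr\vert\leq 2Cm. \]
Now apply $\lim_{r_1}\cdots\lim_{r_m}$. Every $\phi(r_k,r_l)$ becomes~$L$. Since
\[ \sum_{1\leq k<l\leq m}\frac1{l-k}\geq m(\log m-1), \]
we get $\abs L(\log m-1)\leq 2C$ for all~$m$. Hence $L=0$.
\end{proof}

To rule out a primitive, it now suffices to find a test system with
\begin{equation}\label{eq:goal}
\tag{$\dagger$} \Lim\omega(u)\neq0,\qquad\Lim\Phi_0=0,\qquad\Lim\Phi_n=0.
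\end{equation}

\begin{rem}
Antisymmetrised products like \eqref{eq:alt} are familiar from the work of Helton and Howe \cite{HH} and from cyclic cohomology. Pairing with the Hilbert matrix is the classical way to see that triangular truncation is unbounded; see \cite{KP}.
\end{rem}

\section{Proper uniform algebras}\label{s:proper}

As in Sheinberg's theorem, the modules we use are invariant subspaces of $L^2$-spaces. One such subspace is enough in degree one, but we shall need long chains of them. For the disc algebra, the next lemma holds with $f_k=z$ and $d\sigma=\overline z^{\,N}d\theta/2\pi$. The idea of finding a substitute for $z$ in an arbitrary proper uniform algebra goes back to Kislyakov \cite{Kis}; see also \cite{GK}. We prove the version that we need.

\begin{lem}\label{l:chain}
Let $A$ be a proper uniform algebra on $K$, and let $N\geq1$. There are $f_1,\dots,f_{N+1}$ in the unit ball of $A$, and a complex measure $\sigma$ on $K$, such that
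\begin{enumerate}
\item $\norm\sigma\leq1+1/N$ and $\int f_1\cdots f_N\,d\sigma=1$;
\item $\sigma$ annihilates $f_1\cdots f_{N+1}A$;
\item $\norm{f_k-f_{N+1}}\leq1/N$ for all $k$.
\end{enumerate}
\end{lem}

\begin{proof}
We first show that for each $\delta>0$ there are $f\in A$ and a measure $\sigma_0$ annihilating $fA$, with
\begin{equation}\label{eq:inner}
\sigma_0(K)=1,\quad \norm{\sigma_0}\leq1+\delta,\quad\norm f\leq1+\delta,\quad
\abs{\sigma_0}\bigl(\{\abs f<1-\delta\}\bigr)\leq\delta.
\end{equation}

By the Stone--Weierstrass theorem there is $g\in A$ with $\overline g\notin A$. Choose a measure $\nu$ annihilating $A$ with $\int\overline g\,d\nu\neq0$. Then $g_*\nu$ is a non-zero, compactly supported measure on the plane. The Cauchy transform of such a measure converges absolutely almost everywhere, and is non-zero on a set of positive area \cite[Ch.~II, \S8]{Gam}. So for uncountably many $\lambda$ we have
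\[ \int\frac{d\abs\nu}{\abs{g-\lambda}}<\infty,\qquad c_\lambda=\int\frac{d\nu}{g-\lambda}\neq0. \]
For these $\lambda$, the measure $\nu_\lambda=c_\lambda^{-1}(g-\lambda)^{-1}\nu$ annihilates $(g-\lambda)A$, and $\nu_\lambda(K)=1$. All the $\nu_\lambda$ lie in an isometric copy of the separable space $L^1(g_*\abs\nu)$. Hence, given a small $\varepsilon>0$, there are $\lambda\neq\lambda'$ with $\norm{\nu_{\lambda'}-\nu_\lambda}\leq\varepsilon$.

Let $J=(g-\lambda)(g-\lambda')A$. The functional $\nu_{\lambda'}-\nu_\lambda$ vanishes on $J$ and takes the value $\lambda'-\lambda$ at $g-\lambda$. Therefore
\[ \Delta=\dist(g-\lambda,J)\geq\abs{\lambda'-\lambda}/\varepsilon>0. \]
Choose $h\in\Delta^{-1}(g-\lambda)+J$ with $\norm h\leq1+\varepsilon$. By the Hahn--Banach theorem there is a measure $\tau$ of norm $1$ which annihilates $J$ and has $\int h\,d\tau=1$. Put
\[ f=h\Bigl(h-\frac{\lambda'-\lambda}{\Delta}\Bigr),\qquad\sigma_0=h\tau. \]
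The two factors of $f$ lie in $(g-\lambda)A$ and $(g-\lambda')A$ respectively. So $f\in J$, and $\sigma_0$ annihilates~$fA$. We have $\sigma_0(K)=1$, $\norm{\sigma_0}\leq1+\varepsilon$ and $\norm f\leq(1+\varepsilon)(1+2\varepsilon)$. Also $\int(1+\varepsilon-\abs h)\,d\abs\tau\leq\varepsilon$, so $\abs h\geq1-\sqrt\varepsilon$ outside a set of $\abs\tau$-measure at most~$\sqrt\varepsilon$. Since $\abs f\geq\abs h(\abs h-\varepsilon)$, this gives \eqref{eq:inner} when $\varepsilon$ is small enough.

Now choose $0<r<1/(2N)$ with $(1+2r)^N(1-2r)^{-N}<1+1/N$, and take $\delta<r$. For $\lambda_1,\dots,\lambda_N$ in the disc $\{\abs\lambda\leq r\}$, put
\[ f_k=\frac{f-\lambda_k}{1+2r}\quad(1\leq k\leq N),\qquad f_{N+1}=\frac f{1+2r}\,. \]
These functions lie in the unit ball and satisfy~(iii). The mean of $\abs{w-\lambda}^{-1}$ over the disc is at most $2/r$ for every $w$, and at most $(1-2r)^{-1}$ if $\abs w\geq1-\delta$. So if the $\lambda_k$ are independent and uniformly distributed, the expected value of $\int\abs{f_1\cdots f_N}^{-1}d\abs{\sigma_0}$ is at most
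\[ (1+2r)^N\bigl[(1+\delta)(1-2r)^{-N}+\delta(2/r)^N\bigr]. \]
For small $\delta$ this is less than $1+1/N$. Fix $\lambda_1,\dots,\lambda_N$ for which the integral is less than $1+1/N$. Then $\sigma=(f_1\cdots f_N)^{-1}\sigma_0$ satisfies (i) and~(ii).
\end{proof}

We turn to the proof of Theorem~\ref{t:proper}. For each $N$, take the functions and the measure given by Lemma~\ref{l:chain}. We leave $N$ out of the notation. Put
\[ H=L^2\bigl(\abs\sigma/\norm\sigma\bigr),\qquad\Lambda(h)=\int h\,d\sigma, \]
so that $\norm\Lambda\leq1+1/N$. Write $f_{x,y}=f_{x+1}\cdots f_y$, and let $\xi_x$ be $f_{0,x}$ regarded as a vector in~$H$. For $1\leq t\leq N$, let $H_t$ be the closure of $A\xi_t$, and let $P_t$ be the orthogonal projection onto it. The $H_t$ form a decreasing chain of submodules, so each is invariant under $A$ and under all the~$P_s$.

Let $X$ be the Hilbert direct sum of the modules $H_s$, over all pairs $(N,s)$ with $1\leq s\leq N$. For a given $N$, let $\iota_s:H_s\to X$ be the inclusion and let $\rho_s:X\to H_s\subseteq H$ be the coordinate projection.

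Fix $n\geq1$, and suppose that a primitive $G$ exists. We complete the test system by taking $\rho=\rho_{x_0}$ and
\[ u=f_{x_n,N}\otimes f_{x_{n-1},x_n}\otimes\dots\otimes f_{x_0,x_1}\otimes\iota_{x_0}(\xi_{x_0}). \]
Since $f_{x_i,x_{i+1}}f_{x_{i-1},x_i}=f_{x_{i-1},x_{i+1}}$, the face $d_iu$ does not depend on $x_i$ when $0<i<n$.

\subsection*{The value of $\omega(u)$}
Put $\Lambda_x(h)=\Lambda(f_{x,N}h)$, and let $x<t\leq N$. By Lemma~\ref{l:chain}(ii), $\Lambda(f_{x+1,N+1}h)=0$ for all $h\in H_{x+1}$, and hence for all $h\in H_t$. By Lemma~\ref{l:chain}(iii), $\norm{f_{x,N}-f_{x+1,N+1}}\leq1/N$. Therefore
\begin{equation}\label{eq:small}
\norm{\Lambda_x\circ P_t}\leq2/N\qquad(x<t\leq N).
\end{equation}
It follows that
\[ 1=\Lambda_x(\xi_x)\leq2/N+(1+1/N)\norm{(I-P_t)\xi_x}. \]
As $\norm{\xi_x}\leq1$, we deduce that $\norm{P_t\xi_x}^2\leq6/N$ for $x<t$. On the other hand, $P_t\xi_x=\xi_x$ for $t\leq x$.

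Expand $\omega(u)$ using \eqref{eq:alt}. The identity permutation contributes $\Lambda(\xi_N)=1$. For any other $\gamma$, let $i$ be least with $\gamma(i)\neq i$. Then $\gamma(i)>i$, so $t_{\gamma(i)}>x_i$. The corresponding term is obtained by applying contractions, and then $\pm\Lambda$, to $P_{t_{\gamma(i)}}\xi_{x_i}$. Its modulus is thus at most $2\sqrt{6/N}$. Hence $\Lim\omega(u)=1$.

\subsection*{The first face}
Fix $x_1$ and all the later variables, and let
\[ s_1<r_1<s_2<r_2<\dots<s_m<r_m<x_1. \]
Let $v_k$ and $\omega_k$ be the values of $d_0u$ and $\omega$ when $(x_0,t_1)=(s_k,r_k)$. The tensors $v_k$ differ only in their last factors $\iota_{s_k}(\xi_{x_1})$, and these are orthogonal. So for all signs $\varepsilon_k$,
\begin{equation}\label{eq:vk}
\Bigl\Vert\sum_k\varepsilon_kv_k\Bigr\Vert\leq\sqrt m.
\end{equation}

The functional $\omega_k$ is defined using $\rho_{s_k}$. Every vector that occurs in \eqref{eq:alt} then lies in $H_{s_k}$, where $P_{s_k}$ acts as the identity. So $W(P_{s_k},P_{t_2},\dots,P_{t_n})=0$, and
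\[ \omega_k=-\Lambda\circ W(Q_k,P_{t_2},\dots,P_{t_n}),\qquad Q_k=P_{s_k}-P_{r_k}. \]
The projections $Q_k$ are mutually orthogonal. On an elementary tensor whose factors have norm at most $1$, each permutation contributes to $\omega_k$ a term $\pm\pair{Q_kR\rho_{s_k}(\xi)}{\eta}$. Here $\norm R\leq1$ and $\norm\eta\leq2$, and neither $R$ nor $\eta$ depends on~$k$. By Cauchy--Schwarz,
\[ \sum_k\abs{\pair{Q_kR\rho_{s_k}(\xi)}{\eta}}
\leq\Bigl(\sum_k\norm{\rho_{s_k}(\xi)}^2\Bigr)^{1/2}\Bigl(\sum_k\norm{Q_k\eta}^2\Bigr)^{1/2}\leq2. \]
Thus $\norm{\sum_k\varepsilon_k\omega_k}\leq2(n+1)!$. Averaging over the signs and using \eqref{eq:vk}, we obtain
\[ \Bigl\vert\sum_k\pair{Gv_k}{\omega_k}\Bigr\vert
=\Bigl\vert\Av\Bigl\langle G\sum_k\varepsilon_kv_k,\sum_l\varepsilon_l\omega_l\Bigr\rangle\Bigr\vert\leq C\sqrt m. \]
Take the limits in $x_1$ and the later variables, in their usual order, and then apply $\lim_{s_1}\lim_{r_1}\cdots\lim_{s_m}\lim_{r_m}$. Each summand on the left becomes $\Lim\Phi_0$. So $m\abs{\Lim\Phi_0}\leq C\sqrt m$ for all $m$, and $\Lim\Phi_0=0$.

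\subsection*{The last face}
We can write $d_nu=f_{x_{n-1},N}\cdot v$ with $\norm v\leq1$. Since $G$ and $W$ are morphisms,
\[ \Phi_n=\pair{Gv}{\Lambda_{x_{n-1}}\circ W}. \]
Every term of $W$ contains the factor $P_{t_n}$, so $W$ takes values in~$H_{t_n}$. As $x_{n-1}<t_n$, \eqref{eq:small} gives $\abs{\Phi_n}\leq C/N$. Hence $\Lim\Phi_n=0$.

We have verified \eqref{eq:goal}, which contradicts Proposition~\ref{p:ends}. So there is no primitive, and Theorem~\ref{t:proper} is proved.\qed

\medskip
Since $C(K)$ is amenable \cite{Joh}, we obtain the following extension of Sheinberg's theorem.

\begin{cor}
Let $A$ be a uniform algebra on $K$ and let $n\geq1$. Then $\cH^n(A,M^*)=0$ for every bimodule $M$ if and only if $A=C(K)$. In particular, $\wdg A=\wdb A\in\{0,\infty\}$.
\end{cor}

\begin{rem}
Apart from Lemma~\ref{l:chain}, we used only that the norm of $A$ dominates the supremum norm. The lemma holds for the algebra $\ell^1(\mathbb Z_+)$ of absolutely convergent Taylor series, with $f_k=z$. So $\wdg\ell^1(\mathbb Z_+)=\infty$ as well. The choice of coefficients matters here, because for this algebra $\cH^n(A,A^*)=0$ whenever $n\geq2$ \cite{GJW}.
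\end{rem}

\section{$C^*$-algebras}\label{s:cstar}

Since $C(K)$ is amenable, primitives with values in $Y^{**}$ do exist for it. The proof of Theorem~\ref{t:cstar} must therefore use the fact that an element of $Y$ can be approximated by finite sums of elementary tensors. We shall choose a test system whose finer scales are almost invisible to those finite sums.

Let $\cT$ be the tree of sequences of positive integers of length at most~$N$. Write $\abs s$ for the length of $s$, and call $s$ a \emph{leaf} if $\abs s=N$.

\begin{lem}\label{l:tree}
Suppose that $K^{(N)}\neq\emptyset$. There are continuous functions $\varphi_s:K\to[0,1]$ and points $p_s\in K$, for $s\in\cT$, such that $\varphi_s(p_s)=1$ and
\[ \varphi_s\varphi_{s'}=\begin{cases}
\varphi_{s'}&\text{if $s'$ properly extends $s$,}\\
0&\text{if neither of $s,s'$ extends the other.}
\end{cases} \]
\end{lem}

\begin{proof}
We arrange inductively that $p_s\in K^{(N-\abs s)}$ and that $\varphi_s=1$ on an open neighbourhood $U_s$ of~$p_s$. Start with $\varphi_\emptyset=1$.

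If $\abs s<N$, then $Z=U_s\cap K^{(N-\abs s-1)}$ is infinite. Two points of $Z$ have open neighbourhoods in $U_s$ with disjoint closures. One of these neighbourhoods, say $V_1$, has a closure that omits infinitely many points of~$Z$. Repeating this in $U_s\setminus\overline{V_1}$, and so on, gives disjoint open sets $V_1,V_2,\ldots\subseteq U_s$, each meeting~$Z$. For the $k$th immediate successor $s'$ of $s$, choose $p_{s'}\in V_k\cap Z$. By Urysohn's lemma, choose $\varphi_{s'}$ equal to $1$ near $p_{s'}$ and equal to $0$ outside~$V_k$.
\end{proof}

A \emph{full tree with root $s$} is a set $S\subseteq\cT$ of extensions of $s$ with three properties: it contains $s$; it contains every node between $s$ and a member of $S$; and each member that is not a leaf has infinitely many immediate successors in~$S$.

\begin{lem}\label{l:colour}
If the leaves of a full tree are coloured with finitely many colours, then it contains a full tree with the same root whose leaves all have the same colour.
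\end{lem}

\begin{proof}
Working from the leaves towards the root, give each node a colour carried by infinitely many of its immediate successors in the tree. Keep the nodes that are joined to the root by a path of one colour.
\end{proof}

Now let $A\supseteq C(K)$ be as in Theorem~\ref{t:cstar}. For each $N$, fix functions and points as in Lemma~\ref{l:tree}. For each leaf $s$, extend evaluation at $p_s$ to a state $\psi_s$ of~$A$.

Give $\Omega_j=\{-1,1\}^j$ its uniform probability measure. For $i\leq j$ we regard functions on $\Omega_i$ as functions on $\Omega_j$ of the first $i$ coordinates. An \emph{embedding} is an injective map $\beta:\Omega_0\cup\dots\cup\Omega_N\to\cT$ that preserves length and extension. Define a seminorm on $A$ by
\[ \norm a_{(N)}^2=\sup_\beta\ 2^{-N}\sum_{\alpha\in\Omega_N}\psi_{\beta(\alpha)}(a^*a), \]
where the supremum is over all embeddings. Since $\norm{ba}_{(N)}\leq\norm b\,\norm a_{(N)}$, the Hausdorff completion $X_N$ is a left module. Let $X$ be the $\ell^2$-sum of the $X_N$. For a given $N$, let $\kappa:A\to X_N\subseteq X$ be the canonical morphism.

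Fix $n\geq1$, and suppose that there is a primitive $G$ with values in~$Y$. For each $N$, our test system depends on two choices. The first is an embedding~$\beta$. The second is a family of unital $*$-representations $\pi_s$ of $A$, indexed by the leaves, on one infinite-dimensional Hilbert space $E$ with a unit vector $e$, such that
\[ \psi_s(a)=\pair{\pi_s(a)e}{e}\qquad(a\in A). \]
Such families exist: take large multiples of the GNS representations. Note that $\pi_s(f)e=f(p_s)e$ for $f\in C(K)$. We shall specify both choices when we reach the last face. Until then they may be arbitrary.

Let $H=L^2(\Omega_N;E)$, with
\[ (a\cdot h)(\alpha)=\pi_{\beta(\alpha)}(a)h(\alpha),\qquad
\Lambda(h)=2^{-N}\sum_{\alpha\in\Omega_N}\pair{h(\alpha)}{e}. \]
Let $P_t$ be conditional expectation with respect to the first $t$ coordinates. Let $\rho:X\to H$ be zero on the summands other than $X_N$, and put $\rho(\kappa a)=a\cdot e$, where $e$ is viewed as a constant function. This is a contractive morphism.

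For a scalar function $f$ on $\Omega_j$, put
\[ \theta_j(f)=\sum_{\alpha\in\Omega_j}f(\alpha)\varphi_{\beta(\alpha)}\in C(K). \]
By Lemma~\ref{l:tree}, $\norm{\theta_j(f)}\leq\norm f_\infty$, and
\begin{equation}\label{eq:mult}
\theta_j(f)\theta_i(g)=\theta_j(fg)\qquad(i<j).
\end{equation}
For $\alpha\in\Omega_N$, the value of $\theta_j(f)$ at $p_{\beta(\alpha)}$ is $f(\alpha)$. So for scalar functions $g$ on $\Omega_N$, and for $h\in H$,
\begin{equation}\label{eq:act}
\theta_j(f)\cdot(ge)=fge,\qquad\Lambda(\theta_j(f)\cdot h)=\Lambda(fh).
\end{equation}
Finally, the image of \emph{any} embedding contains at most $2^{N-j}$ leaves that extend a given node of length~$j$. Hence
\begin{equation}\label{eq:L2}
\norm{\kappa\theta_j(f)}\leq\norm f_{L^2(\Omega_j)}.
\end{equation}

Let $\Gamma_j$ be the group of the $2^j$ Walsh characters on $\Omega_j$. Choose $g_i\in\Gamma_{x_i}$, for $0\leq i\leq n$, independently and uniformly at random, and put
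\[ a_n=\theta_{x_n}(g_n),\qquad a_i=\theta_{x_{i+1}}(g_{i+1}g_i)\quad(0\leq i<n). \]
We complete the test system by taking
\[ u=\Av\bigl[a_n\otimes\dots\otimes a_0\otimes\kappa\theta_{x_0}(g_0)\bigr]. \]
Since $g_i^2=1$, \eqref{eq:mult} gives $a_ia_{i-1}=\theta_{x_{i+1}}(g_{i+1}g_{i-1})$ for $0<i<n$. So for these $i$, the face $d_iu$ does not depend on~$x_i$.

\subsection*{The value of $\omega(u)$}
If $g$ is a Walsh character, then $P_t(ge)$ is $ge$ when $g\in\Gamma_t$, and is $0$ otherwise. Let $\chi_0=1$, and for $1\leq j\leq n$ let $\chi_j$ be the indicator function of~$\Gamma_{t_j}$. By \eqref{eq:alt}, \eqref{eq:act} and independence,
\[ \omega(u)=\Av\det\bigl[\chi_j(g_i)\bigr]_{i,j=0}^n=\det\bigl[\Av\chi_j(g_i)\bigr]_{i,j=0}^n. \]
The entry $\Av\chi_j(g_i)$ equals $1$ if $j=0$ or $i<j$. Otherwise it equals $2^{t_j-x_i}$, which has limit~$0$. In the limiting matrix, subtract column $0$ from each of the others. The result is lower triangular, with diagonal $1,-1,\dots,-1$. Hence $\Lim\omega(u)=(-1)^n$.

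\subsection*{The first face}
By \eqref{eq:mult},
\[ d_0u=\Av\bigl[a_n\otimes\dots\otimes a_1\otimes\kappa\theta_{x_1}(g_1)\bigr]. \]
Put $h_i=g_ig_1$ for $1\leq i\leq n$. Since $\Gamma_{x_1}$ is a subgroup of each of these $\Gamma_{x_i}$, the family $(h_i)$ is independent of~$g_1$. We condition on this family. The factors $a_i=\theta_{x_{i+1}}(h_{i+1}h_i)$, for $1\leq i<n$, are then fixed, while $a_n=\theta_{x_n}(h_ng_1)$.

The action of $A$ and the operators $P_t$ are contractive on both $L^2(\Omega_N;E)$ and $L^\infty(\Omega_N;E)$. Moreover, $P_{t_1}$ maps the first space to the second with norm at most $2^{t_1/2}$, and it occurs in every term of~$W$. Hence
\[ \norm{W:Y\to L^\infty(\Omega_N;E)}\leq(n+1)!\,2^{t_1/2}. \]
Combining this with \eqref{eq:L2}, we see that for each $\alpha\in\Omega_N$ the formula
\[ \ell_\alpha(f)=\bigl\langle\bigl[WG\bigl(1\otimes a_{n-1}\otimes\dots\otimes a_1\otimes\kappa\theta_{x_1}(f)\bigr)\bigr](\alpha),\,e\bigr\rangle \]
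defines a functional on $L^2(\Omega_{x_1})$ of norm at most $2^{t_1/2}C$. (If $n=1$, the factors $a_i$ are absent.)

Since $WG$ is a morphism, \eqref{eq:act} shows that $\Phi_0$ is the average, over $(h_i)$ and $\alpha$, of
\[ 2^{-x_1}\sum_{g\in\Gamma_{x_1}}h_n(\alpha)g(\alpha)\ell_\alpha(g). \]
The characters are orthonormal, so $\sum_g\abs{\ell_\alpha(g)}^2\leq2^{t_1}C^2$. Cauchy--Schwarz now gives
\[ \abs{\Phi_0}\leq2^{(t_1-x_1)/2}C. \]
Hence $\Lim\Phi_0=0$.

\subsection*{The last face}
We have $d_nu=\Av[a_na_{n-1}\cdot v]$, where
\[ v=1\otimes a_{n-2}\otimes\dots\otimes a_0\otimes\kappa\theta_{x_0}(g_0), \]
again with the factors $a_i$ absent if $n=1$. Fix~$N$. Let $\cV_j$ be the set of all tensors $v$ that arise from integers $x_0<\dots<x_{n-1}=j$ and characters $g_0,\dots,g_{n-1}$. This set is finite, and possibly empty. It depends only on the restriction of $\beta$ to $\Omega_0\cup\dots\cup\Omega_j$, and not on the representations~$\pi_s$.

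\begin{lem}\label{l:choice}
One can choose $\beta$ and $(\pi_s)$ so that
\[ \norm{W(P_{t_1},\dots,P_{t_n})\,Gv}\leq1/N \]
whenever $v\in\cV_j$, $t_1<\dots<t_n\leq N$ and $j<t_n$.
\end{lem}

\begin{proof}
We proceed in stages $j=0,\dots,N-1$. At the start of stage $j$ we have:
\begin{itemize}
\item the values of $\beta$ on $\Omega_0\cup\dots\cup\Omega_j$;
\item for each $\alpha\in\Omega_j$, a full tree $S_\alpha$ with root $\beta(\alpha)$, inside which the images of all extensions of $\alpha$ will be chosen;
\item a family $(\pi_s)$, and a finite-dimensional subspace of $E$ containing $e$, which we call the \emph{frozen} subspace.
\end{itemize}
A representation $\pi_s$ will only ever be changed by conjugating it with a unitary that fixes the frozen subspace pointwise. This does not alter~$\psi_s$. Initially $S_\emptyset=\cT$, the family $(\pi_s)$ is arbitrary, and the frozen subspace is~$\mathbb Ce$.

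At stage $j$ the set $\cV_j$ is already determined. For each $v\in\cV_j$ we have $Gv\in Y$. So there is $w_v\in B_n$ with
\begin{equation}\label{eq:approx}
\norm{Gv-q(w_v)}\leq\frac1{2N(n+1)!}\,,
\end{equation}
which is a finite linear combination of tensors $b_n\otimes\dots\otimes b_0\otimes\xi$. By density and scaling, we may assume that the $X_N$-coordinate of each $\xi$ has the form $\kappa(b_{-1})$, and that $b_{-1},b_0,\dots,b_n$ lie in the unit ball of~$A$. Let $F$ be the finite set of all the elements $b_i$ that occur. Let $c\geq1$ bound the sum of the moduli of the coefficients in each $w_v$, and put $\delta=1/(2Nc(n+2)!)$.

Let $E_0$ be the frozen subspace. We construct finite-dimensional spaces $E_0\subseteq E_1\subseteq\dots\subseteq E_{n+2}$, and adjust the $\pi_s$, so that for every leaf $s$,
\begin{equation}\label{eq:flag}
\pi_s(b)E_l\subseteq E_{l+1}\qquad(b\in F,\ 0\leq l\leq n+1).
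\end{equation}
Given $E_l$, take any $E_{l+1}\supseteq E_l$ of dimension $(\abs F+1)\dim E_l$. For each $s$ there is a unitary that fixes $E_l$ pointwise and maps $E_l+\sum_{b\in F}\pi_s(b)E_l$ into~$E_{l+1}$. Conjugate $\pi_s$ by it. This gives \eqref{eq:flag} for $l$ and preserves it for smaller indices. When all the spaces are chosen, we freeze~$E_{n+2}$. By \eqref{eq:flag}, the restrictions $\pi_s(b)|_{E_{n+1}}$, for $b\in F$, will not change at any later stage.

These restrictions lie in the unit ball of $\cL(E_{n+1},E_{n+2})$, which is compact. By Lemma~\ref{l:colour}, we can shrink each $S_\alpha$ so that
\begin{equation}\label{eq:close}
\bigl\Vert(\pi_s(b)-\pi_{s'}(b))|_{E_{n+1}}\bigr\Vert\leq\delta
\qquad(b\in F;\ s,s'\text{ leaves of }S_\alpha).
\end{equation}
Fix one leaf $s_\alpha$ of each~$S_\alpha$. Let $\beta(\alpha,1)$ and $\beta(\alpha,-1)$ be distinct immediate successors of $\beta(\alpha)$ in $S_\alpha$, and take the parts of $S_\alpha$ that extend them as the new trees. This ends stage~$j$.

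When all the stages are complete, let $v\in\cV_j$ and $t_n>j$, and use the notation of stage~$j$. Expand $W(w_v)$ by \eqref{eq:alt}. Each term is obtained from the constant function $e$ by applying $n+2$ elements of $F$, with conditional expectations or the identity in between. Replace the action of each $b\in F$ by the operator which, on the extensions of $\alpha\in\Omega_j$, acts pointwise as $\pi_{s_\alpha}(b)$. Make these replacements one at a time. By \eqref{eq:flag}, the functions being acted on always take values in~$E_{n+1}$. So by \eqref{eq:close}, the total change in $W(w_v)$ has norm at most
\[ c\,(n+1)!\,(n+2)\,\delta=\frac1{2N}\,. \]
After the replacements, every function that occurs depends only on the first $j$ coordinates. The operator $P_{t_n}$ acts on such functions as the identity, so the alternating sum is zero. Thus $\norm{W(w_v)}\leq1/(2N)$, and \eqref{eq:approx} finishes the proof.
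\end{proof}

For each $N$, make the choices given by Lemma~\ref{l:choice}. Since $WG$ is a morphism and $x_{n-1}<t_n$, we have
\[ \abs{\Phi_n}=\bigl\vert\Av\,\Lambda(a_na_{n-1}\cdot WGv)\bigr\vert\leq1/N. \]
Hence $\Lim\Phi_n=0$. Once again \eqref{eq:goal} holds, contradicting Proposition~\ref{p:ends}. So no primitive takes its values in $Y$, and Theorem~\ref{t:cstar} is proved.\qed

\medskip
A compact space with a non-empty perfect subset has infinite height. This applies to uncountable compact metric spaces and to the character space of $\ell^\infty$, and every infinite-dimensional von Neumann algebra contains a unital copy of~$\ell^\infty$. We therefore have the following.

\begin{cor}\label{c:examples}
We have $\dg A=\db A=\infty$ in each of these cases:
\begin{enumerate}
\item $A=C(K)$ for an uncountable compact metric space $K$, such as $[0,1]$;
\item $A$ is a unital $C^*$-algebra with a self-adjoint element whose spectrum is uncountable, such as the CAR algebra;
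\item $A$ is an infinite-dimensional von Neumann algebra.
\end{enumerate}
\end{cor}

\begin{rem}
Theorem~\ref{t:cstar} does not apply to the unitisation of the compact operators on $\ell^2$, since its commutative $C^*$-subalgebras have spectra of finite height. Also, our coefficient modules are built from the bar resolution. The method therefore leaves open whether $\cH^n(A,A^*)$ vanishes for the disc algebra when $n\geq2$, the case $n=1$ being the one computed in \cite{CH}.
\end{rem}

\end{document}
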